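# Profile Estimators of Monotone Single-Index Models Converge at Rate $n^{4/9}$

Claude

*Autonomous unpublished manuscript*

**Abstract.** We determine, up to logarithmic factors, the rate of convergence of the profile estimator of the index in the monotone single-index model. The estimators covered include Cosslett's distribution-free maximum likelihood estimator for binary choice and the monotone least squares estimator. Both are known to converge at rate at least $n^{1/3}$, and it has been an open question whether they are $\sqrt n$-consistent. We show that they are not, and that the exact exponent is $4/9$. The proof writes the profile criterion in terms of a two-step statistic, the mean of the outcome given that the index exceeds one of its quantiles.

**Keywords:** Binary Choice, Current Status Regression, Isotonic Regression, Marginal Expected Shortfall, Rate of Convergence

**JEL classification:** C13, C14, C25

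## 1 Introduction

In this paper, we settle a long-standing question about the *monotone single-index model*
$$\mathbb E[Y\mid X]=\psi_0(\alpha_0'X),$$
where both the direction $\alpha_0$ and the nondecreasing link $\psi_0$ are unknown. The most direct estimator minimizes an empirical loss jointly over directions and nondecreasing links. It needs no tuning parameter. The question is whether its index component is $\sqrt n$-consistent.

The estimator arises in several fields. First, for binary outcomes and the log loss, it is the distribution-free maximum likelihood estimator of Cosslett (1983), who proved its consistency. Second, it is the maximum likelihood estimator in linear regression with current status data, for which Murphy, van der Vaart and Wellner (1999) obtained the rate $n^{1/3}$. Third, for the squared error, it is the least squares estimator of Balabdaoui, Durot and Jankowski (2019), who also obtained $n^{1/3}$. Whether the index attains the parametric rate is left open in that paper, in Groeneboom and Hendrickx (2018) and in Balabdaoui and Groeneboom (2021). To our knowledge, no exponent above $1/3$ has been established, and no result excludes $1/2$.

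We make three contributions. First, we improve the rate to $n^{4/9}$, up to logarithms. Second, we prove a matching lower bound. It holds in every model that satisfies our assumptions, including probit and logit models with uniformly distributed regressors. Third, we obtain both bounds at once for a class of losses that contains the log loss and the squared error.

On the technical side, our representation of the profile criterion resembles the *regressions under adverse conditions* of Dimitriadis and Hoga (2023). Their first step defines an event by letting a distress variable exceed its quantile. Their second step averages the outcome over that event, which estimates the Marginal Expected Shortfall (MES). We take the index $\alpha'X$ as the distress variable and show that the profile criterion depends on the data only through this two-step statistic, taken at all quantile levels.

Each step has a counterpart in the proof. The quantile step removes the first-order effect of $\alpha$ on the distribution of the isotonic overfit, which lets us control the mean of the criterion. The truncation in the second step is discontinuous in $\alpha$, and it determines the variance. In Dimitriadis and Hoga (2023) this discontinuity does not affect the rate, because the lexicographic losses of Fissler and Hoga (2024) give the second step no say in the choice of the event. The profile estimator does let the second-step loss choose the event, and this costs it the parametric rate.

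Our result concerns the estimator and not the model. Under smoothness conditions, $\sqrt n$-consistency is achieved by kernel methods (Ichimura, 1993; Klein and Spady, 1993) and by solving score equations (Groeneboom and Hendrickx, 2018; Balabdaoui, Groeneboom and Hendrickx, 2019). The mechanism is related to the cube-root asymptotics of Kim and Pollard (1990), with the difference that about $n^{1/3}$ thresholds act together. Our blocking argument follows the analysis of global isotonic functionals, as in Durot (2007). The principle that a maximum with few near-maximizers has a large variance is familiar from Chatterjee (2014).

Section 2 introduces the model and the estimator. Section 3 states the main result, and Section 4 concludes. Appendix A contains the proofs, and Appendix B verifies the assumptions for our examples.

## 2 Modeling and Estimation

### 2.1 The Model

We observe independent copies $(X_i,Y_i)$, $i=1,\dots,n$, of $(X,Y)\in\mathbb R^d\times[0,1]$, where $d\ge2$ is fixed. The true direction satisfies $\|\alpha_0\|=1$. The conditional law of $Y$ given $X$ depends only on $U=\alpha_0'X$. We denote it by $Q_U$ and its mean by $\psi_0(U)$.

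**Example 1.** Let $X$ be supported on a ball or a full-dimensional convex polytope, with a density that is positive and Lipschitz there. Let $\psi_0$ be twice continuously differentiable with positive derivative.

(a) *Binary choice.* $Y\in\{0,1\}$ and $0<\psi_0<1$.

(b) *Additive errors.* $Y=\psi_0(U)+\varepsilon$, where $\varepsilon$ is centered, is independent of $X$, and has a compactly supported $C^2$ density. The outcome is rescaled to $[0,1]$, which does not affect least squares.

### 2.2 Parameter Estimation

For a weight function $w$ on $(0,1)$, consider the loss
$$S_w(m,y)=\int_0^1 w(\lambda)\big[(y-\lambda)_+-(y-\lambda)\mathbb 1_{\{m>\lambda\}}\big]\,d\lambda .$$
This is the mixture form of the consistent losses for the mean (Ehm, Gneiting, Jordan and Krüger, 2016). The choice $w=2$ gives $(y-m)^2$. For binary $y$, the choice $w(\lambda)=1/\{\lambda(1-\lambda)\}$ gives the negative log-likelihood.

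Let $\mathcal A$ be a set of unit vectors that contains a neighborhood of $\alpha_0$ in the sphere. This also covers normalizations that fix one coefficient. A *profile estimator* is any
$$\widehat\alpha_n\in\arg\min_{\alpha\in\mathcal A}\ \min_{\psi:\mathbb R\to[0,1]\text{ nondecreasing}}\ \sum_{i=1}^nS_w\big(\psi(\alpha'X_i),Y_i\big).$$

### 2.3 The Profile Criterion under Adverse Conditions

Let $\widehat{\mathrm{MES}}_k(\alpha)$ be the average of the $Y_i$ over the $k$ observations with the largest values of $\alpha'X_i$. Define
$$M(\alpha,\lambda)=\max_{t\in[-\infty,\infty]}\sum_i(Y_i-\lambda)\mathbb 1_{\{\alpha'X_i>t\}}=\max_k\,k\big\{\widehat{\mathrm{MES}}_k(\alpha)-\lambda\big\},$$
where $k\geq0$ ranges over the counts that do not split ties.

**Proposition 1.** *The profile estimators are exactly the maximizers over $\mathcal A$ of*
$$\Delta(\alpha)=\int_0^1w(\lambda)\big[M(\alpha,\lambda)-M(\alpha_0,\lambda)\big]\,d\lambda .$$

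This rests on the known level-set description of isotonic regression; see Jordan, Mühlemann and Ziegel (2022). The function $\Delta$ takes finitely many values, so a maximizer exists.

## 3 Asymptotics for the Profile Estimators

Let $K<\infty$ be a large constant. For signed measures, $\|\cdot\|$ denotes the total variation norm.

**Assumption 1.** (i) $X$ has bounded support and a bounded density $p$, which is bounded away from zero on some ball. (ii) $\int|p(x+t\alpha_0)-p(x)|\,dx\le K|t|$ for all $t$.

**Assumption 2.** $U$ has support $[u_-,u_+]$. For some $\kappa_-,\kappa_+\ge0$, its density $f$ satisfies
$$K^{-1}\le \frac{f(u)}{(u-u_-)^{\kappa_-}(u_+-u)^{\kappa_+}}\le K,\qquad u\in(u_-,u_+).$$

**Assumption 3.** For all $u,\tilde u\in[u_-,u_+]$:

(i) there is a signed measure $\dot Q_u$ with $\|\dot Q_u\|\le K$ and $\|Q_{\tilde u}-Q_u-(\tilde u-u)\dot Q_u\|\le K(\tilde u-u)^2$;

(ii) $\psi_0'(u)\ge K^{-1}$ and $\operatorname{Var}(Y\mid U=u)\ge K^{-1}$.

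**Assumption 4.** $w$ is continuous and positive, and $w(\lambda)\le K/\{\lambda(1-\lambda)\}$.

Assumption 1 allows the density of $X$ to jump at the boundary of its support. Assumption 2 allows the index density to vanish at its endpoints, as it does for most bounded designs. Assumption 3 makes the model smooth and excludes noiseless outcomes. It also keeps $\psi_0$ away from $0$ and $1$. Assumption 4 covers both losses of Section 2.2.

**Theorem 1.** *Suppose Assumptions 1–4 hold. Then every sequence of profile estimators satisfies*

*(i)* $\ \displaystyle\lim_{n\to\infty}\mathbb P\big\{\|\widehat\alpha_n-\alpha_0\|\le n^{-4/9}(\log n)^{3}\big\}=1$,

*(ii)* $\ \displaystyle\liminf_{n\to\infty}\mathbb P\big\{\|\widehat\alpha_n-\alpha_0\|\ge n^{-4/9}(\log n)^{-22}\big\}\ge\tfrac12$.

*In particular, $n^{\gamma}(\widehat\alpha_n-\alpha_0)$ is bounded in probability for every $\gamma<4/9$ and for no $\gamma>4/9$.*

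**Remark 1 (The exponent).** At distance $\delta$ from $\alpha_0$, a localized version of $\Delta$ has mean of order $-n\delta^2$. Its standard deviation in the relevant range is $n^{1/3}\delta^{1/2}$, up to logarithms. The reason is that the isotonic fit has about $n^{1/3}$ jumps of height $n^{-1/3}$, and about $n\delta$ observations cross each of them. The mean and the standard deviation balance at $\delta=n^{-4/9}$.

**Remark 2 (The role of the quantile step).** The isotonic overfit contributes a term of order $n^{1/3}$ to the criterion, but the comparison of directions takes place at order $n^{1/9}$. We never compute the expected overfit. Instead, Lemma U.1 shows that the joint law of the outcome and the *quantile level* of the index moves by only $O(\delta^2)$ in total variation. The expected overfits therefore cancel. With thresholds on the scale of the index itself, the law would in general move at order $\delta$, which is too much for this argument.

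## 4 Conclusion

Profile estimation with an isotonic link attains neither the cube-root nor the parametric rate. Its exponent is $4/9$, for Cosslett's estimator and for least squares alike. Inference that treats these estimators as $\sqrt n$-normal is therefore invalid, and the score estimators cited above improve on them by a polynomial factor.

We have not optimized the logarithmic factors, and we do not derive a limit distribution. Unbounded regressors and outcomes are also outside our assumptions.

## Appendix

### Notation

We write $L=\log n$. Positive constants $c,C$ depend only on the model and $w$, and may change between lines. An event holds *with overwhelming probability* (w.o.p.) if it fails with probability $O(n^{-A})$ for every $A$. For statements about a fixed parameter value, this is uniform in that value.

Unless stated otherwise, the sample size is a Poisson variable $N$ with mean $n$, so that the data form a Poisson process. Since $\mathbb P\{N=n\}\ge cn^{-1/2}$, whatever holds w.o.p. for this sample also holds w.o.p. for the sample of size $n$.

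After a translation and a rotation, $X=(U,V')'$ with $\|V\|\le K$, and $p\ge c$ on the ball of radius $2r$ around the origin. We identify $\theta\in\mathbb R^{d-1}$ with the direction of $(1,\theta')'$. For small $\theta$, its distance from $\alpha_0$ lies between $\|\theta\|/2$ and $\|\theta\|$.

Let $F_\theta$ be the distribution function of $U+\theta'V$, and let $F=F_0$. Define
$$R^\theta=F_\theta(U+\theta'V),\qquad H(\theta,\beta)=\{R^\theta>\beta\}.$$
Then $R^\theta$ is uniform on $[0,1]$, and $H(\theta,\beta)$ is the half-space on which the index exceeds its $\beta$-quantile. Half-spaces are open, and $\emptyset$ and $\mathbb R^d$ count as half-spaces. From $|\theta'V|\le K\|\theta\|$ we get $F(U-2K\|\theta\|)\le R^\theta\le F(U+2K\|\theta\|)$. Hence
$$|R^\theta-R^0|\le C\|\theta\|,\qquad H(\theta,\beta)\,\triangle\,H(0,\beta)\subset\big\{|U-F^{-1}(\beta)|\le2K\|\theta\|\big\}.\tag{A.1}$$

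Let $\Lambda=\psi_0([u_-,u_+])$ and $\Lambda_0=\psi_0([-r/2,r/2])$. On $\Lambda$, the weight $w$ is bounded above and away from zero. For $\lambda\in\Lambda$, put $\beta_\lambda=F(\psi_0^{-1}(\lambda))$ and $H_\lambda=\{U>\psi_0^{-1}(\lambda)\}$. Put $H_\lambda=\mathbb R^d$ for $\lambda$ below $\Lambda$ and $H_\lambda=\emptyset$ for $\lambda$ above it. Finally,
$$T(H,\lambda)=\sum_i(Y_i-\lambda)\mathbb 1_{\{X_i\in H\}},\qquad \pi(H,\lambda)=\mathbb P\{X\in H\triangle H_\lambda\},$$
$$D(H,\lambda)=\mathbb E\big[|\psi_0(U)-\lambda|\,\mathbb 1_{\{X\in H\triangle H_\lambda\}}\big].$$

## A Proof of Theorem 1

Section A.1 proves Proposition 1 and localizes the criterion. Sections A.2 and A.3 prove parts (i) and (ii). Each section gives the main argument first and the supporting lemmas afterwards.

### A.1 Representation and Localization

**Proof of Proposition 1.** Fix $\alpha$. For nondecreasing $\psi$, the set $\{i:\psi(\alpha'X_i)>\lambda\}$ has the form $\{i:\alpha'X_i>t\}$. The empirical loss is therefore at least
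$$\int_0^1w(\lambda)\Big[\sum_i(Y_i-\lambda)_+-M(\alpha,\lambda)\Big]d\lambda .$$
This is finite, because the bracket lies between $0$ and $n\min(\lambda,1-\lambda)$.

Let $A_\lambda$ be a set of observations attaining $M(\alpha,\lambda)$. For $\lambda<\tilde\lambda$, adding the two optimality inequalities gives $|A_\lambda|\ge|A_{\tilde\lambda}|$, and hence $A_\lambda\supset A_{\tilde\lambda}$. So $\psi(\alpha'X_i)=\sup\{\lambda:i\in A_\lambda\}$, with $\sup\emptyset=0$, defines a nondecreasing link that attains the bound. ∎

Set $\Theta=\{\theta:\|\theta\|\le n^{-1/3}L\}$ and $h=1/\lfloor n^{1/3}L^{-2}\rfloor$.

**Proposition 2.** *The following hold w.o.p.*

*(a) For all $\alpha$, the levels $\lambda\notin\Lambda$ contribute at most $CL^3$ in absolute value to $\Delta(\alpha)$.*

*(b) Every $\alpha$ with $\Delta(\alpha)\ge0$ corresponds to some $\theta\in\Theta$.*

*(c) For all $\theta\in\Theta$ and $\lambda\in\Lambda$, every half-space $H=\{U+\theta'V>t\}$ that attains $M(\theta,\lambda)$ satisfies $D(H,\lambda)\le Cn^{-2/3}L^2$ and $\pi(H,\lambda)\le Cn^{-1/3}L$.*

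**Proof.** By Lemma 1 below, w.o.p. and for all $H$ and $\lambda$,
$$\big|T(H,\lambda)-T(H_\lambda,\lambda)+nD(H,\lambda)\big|\le C\big(L\sqrt{n\pi(H,\lambda)}+L^2\big).\tag{A.2}$$
Since $\psi_0(U)$ has a bounded density, $D\ge c\pi^2$. Young's inequality then gives
$$T(H,\lambda)-T(H_\lambda,\lambda)\le-\tfrac12nD(H,\lambda)+Cn^{1/3}L^{4/3}.\tag{A.3}$$

(a) Let $\lambda$ have distance $x>0$ from $\Lambda$. Then $H_\lambda$ is available for every $\alpha$, and $D\ge x\pi$. By (A.2),
$$0\le M(\alpha,\lambda)-T(H_\lambda,\lambda)\le C\min(L^2/x,\,n).$$
Now suppose that $\lambda$ is close to $0$ or $1$, so that $x\ge c$. Then (A.2) forces $n\pi\le CL^2$ at a maximizer. By Lemma 1, the maximizer and $H_\lambda$ differ in at most $CL^2$ observations. So the difference above is at most $CL^2\min(\lambda,1-\lambda)$. Integrating these bounds against $w$ proves (a).

(b) Let $\lambda\in\Lambda_0$, and let $H$ have inner unit normal $\alpha$. Consider the ball of radius $r$ around $(\psi_0^{-1}(\lambda),0)$. The hyperplanes through its center with normals $\alpha$ and $\alpha_0$ bound two opposite wedges, and $H\triangle H_\lambda$ contains one of them up to a null set. Thus
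$$\pi(H,\lambda)\ge c\|\alpha-\alpha_0\|,\qquad\lambda\in\Lambda_0.\tag{A.4}$$
Combine this with (A.3), part (a) and $M(\alpha_0,\lambda)\ge T(H_\lambda,\lambda)$. We obtain $\Delta(\alpha)\le-cn\|\alpha-\alpha_0\|^2+Cn^{1/3}L^{4/3}$, which proves (b).

(c) By (A.1), the competitor $H(\theta,\beta_\lambda)$ has $\pi\le C\|\theta\|$ and $D\le C\|\theta\|^2$. So (A.2) gives $M(\theta,\lambda)-T(H_\lambda,\lambda)\ge-Cn^{1/3}L^2$. Now apply (A.3) and $D\ge c\pi^2$. ∎

For $\theta\in\Theta$ and $\lambda\in\Lambda$, define the window $W_\lambda=[\beta_\lambda-h,\beta_\lambda+h]\cap[0,1]$ and
$$\widetilde M(\theta,\lambda)=\max_{\beta\in W_\lambda}T\big(H(\theta,\beta),\lambda\big),\qquad \widetilde\Delta(\theta)=\int_\Lambda w(\lambda)\big[\widetilde M(\theta,\lambda)-\widetilde M(0,\lambda)\big]d\lambda .$$
Let $\widehat\beta(\theta,\lambda)$ be the smallest maximizer.

For fixed $\theta$, almost surely every set $\{i:U_i+\theta'V_i>t\}$ has the form $\{i:R_i^\theta>\beta\}$. Also, $|\beta-\beta_\lambda|\le\pi(H(\theta,\beta),\lambda)$. So Proposition 2 shows that, for each fixed $\theta\in\Theta$, w.o.p.
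$$\sup_{\lambda\in\Lambda}|\widehat\beta(\theta,\lambda)-\beta_\lambda|\le h/2,\qquad|\Delta(\theta)-\widetilde\Delta(\theta)|\le CL^3.\tag{A.5}$$

#### A.1.1 Supplementary Result for Localization

**Lemma 1.** *Consider a sample of fixed size $k\le n$, or of Poisson size with mean $k=n$. Then w.o.p., for all differences $A=H\setminus\tilde H$ of half-spaces and for both $\xi=Y$ and $\xi=1$,*
$$\Big|\sum_i\xi_i\mathbb 1_{\{X_i\in A\}}-k\,\mathbb E\big[\xi\mathbb 1_{\{X\in A\}}\big]\Big|\le C\big(L\sqrt{k\,\mathbb P\{X\in A\}}+L^2\big).$$

**Proof.** Round normals and offsets to a fine grid. By Assumption 1(i), this gives $n^{O(1)}$ pairs $(A_-,A_+)$ with $\mathbb P\{X\in A_+\setminus A_-\}\le1/n$, such that each $A$ lies between the members of some pair on the support of $X$. By Bernstein's inequality, the bound fails for a given $A_\pm$ with probability at most $2e^{-cL^2}$. A union bound and $\xi\ge0$ complete the proof. ∎

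### A.2 The Upper Bound

**Proof of Theorem 1(i).** Fix $\theta\in\Theta$ and write $\widetilde\Delta(\theta)=\sum_j\Delta_j$ as in Lemma U.3. Clip each $\Delta_j$ to $[-B_j,B_j]$. This leaves the sum unchanged w.o.p. Since $|\Delta_j|\le CN$, it changes the mean of the sum by $o(1)$.

Apply Hoeffding's inequality separately to the five residue classes of $j$ modulo $5$. This shows that w.o.p.
$$\big|\widetilde\Delta(\theta)-\mathbb E\widetilde\Delta(\theta)\big|\le CL\Big(\sum_jB_j^2\Big)^{1/2}+1\le CL^4\big(n^{1/3}\|\theta\|^{1/2}+1\big).$$
With Lemma U.2 and (A.5), we get w.o.p.
$$\Delta(\theta)\le-cn\|\theta\|^2+CL^4\big(n^{1/3}\|\theta\|^{1/2}+1\big).\tag{A.6}$$

By a union bound, (A.6) holds simultaneously on an $n^{-2}$-net of $\Theta$. If $\|\theta-\tilde\theta\|\le n^{-2}$, then $\{U+\theta'V>t\}$ and $\{U+\tilde\theta'V>t\}$ differ by a set of probability $O(n^{-2})$. Lemma 1 and Proposition 2(a) therefore give $|\Delta(\theta)-\Delta(\tilde\theta)|\le CL^3$. So (A.6) holds w.o.p. for all $\theta\in\Theta$ at once. The same is then true for the sample of size $n$.

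A profile estimator has $\Delta(\widehat\alpha_n)\ge0$. By Proposition 2(b), it corresponds to some $\widehat\theta\in\Theta$. Then (A.6) yields $\|\widehat\theta\|\le Cn^{-4/9}L^{8/3}$. ∎

#### A.2.1 Supplementary Results for the Upper Bound

**Lemma U.1.** *Let $P_\theta$ be the law of $(R^\theta,Y)$. Then $\|P_\theta-P_0\|\le C\|\theta\|^2$.*

**Proof.** Let $g$ be measurable with $|g|\le1$, and put $q=F^{-1}(R^\theta)$. The two-sided bound preceding (A.1) gives $|U-q|\le2K\|\theta\|$. Expand $Q_U$ around $Q_q$ using Assumption 3(i). Since $R^\theta$ and $R^0$ are both uniform,
$$\int g\,d(P_\theta-P_0)=\mathbb E\big[\gamma(R^\theta)U\big]-\mathbb E\big[\gamma(R^0)U\big]+O(\|\theta\|^2),$$
where $\gamma(\beta)=\int g(\beta,y)\,\dot Q_{F^{-1}(\beta)}(dy)$ satisfies $|\gamma|\le K$.

It remains to bound the difference of the two expectations by $C\|\gamma\|_\infty\|\theta\|^2$. By approximation in $L^1[0,1]$, we may take $\gamma$ smooth. We may also add independent $N(0,\epsilon^2)$ noise to $U$, recompute the ranks, and let $\epsilon\to0$ at the end. The smoothed density, still denoted by $p$, satisfies $\iint|\partial_up|\le K$ by Assumption 1(ii).

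For $s\in[0,1]$, put $J=\theta'V$, $I=U+sJ$ and
$$m_k(t)=\int(\theta'v)^k\,p(t-s\theta'v,v)\,dv,\qquad k=0,1,2.$$
Here $m_0>0$ is the density of $I$. We have $\partial_sR^{s\theta}=m_0(I)J-m_1(I)$, which has conditional mean zero given $I$. Write $U=I-sJ$ and $\nu=m_2-m_1^2/m_0$. Then
$$\frac{d}{ds}\mathbb E\big[\gamma(R^{s\theta})U\big]=-s\int(\gamma\circ F_{s\theta})'\,\nu\,dt=s\int(\gamma\circ F_{s\theta})\,\nu'\,dt .$$
The boundary terms vanish because $0\le\nu\le K^2\|\theta\|^2m_0$. With $\mu=m_1/m_0$,
$$\nu'(t)=\int\{\theta'v-\mu(t)\}^2\,\partial_up(t-s\theta'v,v)\,dv .$$
Hence $\int|\nu'|\le4K^3\|\theta\|^2$. Integrating over $s$ proves the claim. ∎

The last calculation is essentially the formula for the second derivative of a portfolio quantile in Gouriéroux, Laurent and Scaillet (2000).

**Lemma U.2.** *For large $n$ and all $\theta\in\Theta$, we have $-Cn\|\theta\|^2\le\mathbb E\widetilde\Delta(\theta)\le-cn\|\theta\|^2$.*

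**Proof.** Split $\widetilde M(\theta,\lambda)=T(H(\theta,\beta_\lambda),\lambda)+O_\theta(\lambda)$, where
$$O_\theta(\lambda)=\max_{\beta\in W_\lambda}\sum_i(Y_i-\lambda)\big(\mathbb 1_{\{R_i^\theta>\beta\}}-\mathbb 1_{\{R_i^\theta>\beta_\lambda\}}\big)$$
is the overfit. The first terms contribute $-n\int_\Lambda w(\lambda)D(H(\theta,\beta_\lambda),\lambda)\,d\lambda$ to $\mathbb E\widetilde\Delta(\theta)$. This lies between $-Cn\|\theta\|^2$ and $-cn\|\theta\|^2$, by (A.1), (A.4) and $D\ge c\pi^2$.

For every $\theta$, the overfit $O_\theta(\lambda)$ is the same function of the Poisson process $\{(R_i^\theta,Y_i)\}$ restricted to $W_\lambda\times[0,1]$. Adding a point changes it by at most one. Coupling the two processes through the common part of their intensities gives
$$|\mathbb EO_\theta(\lambda)-\mathbb EO_0(\lambda)|\le n\,|P_\theta-P_0|\big(W_\lambda\times[0,1]\big).$$
By uniform continuity of $\psi_0\circ F^{-1}$, the length of $\{\lambda:\beta\in W_\lambda\}$ tends to zero uniformly in $\beta$. By Fubini's theorem and Lemma U.1, the overfits contribute $o(n\|\theta\|^2)$. ∎

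**Lemma U.3.** *Fix $\theta\in\Theta$. Then $\widetilde\Delta(\theta)=\sum_{j=1}^{1/h}\Delta_j$ for a $4$-dependent sequence with $|\Delta_j|\le CN$. Moreover, w.o.p. $|\Delta_j|\le B_j$ for all $j$, where the $B_j$ are deterministic and, for some $\eta>0$,*
$$\sum_jB_j^2\le CL^4\big(nh\|\theta\|+1\big),\qquad\max_jB_j^2\le CL^4\big(nh^{1+\eta}\|\theta\|+1\big).$$

**Proof.** Divide $[0,1]$ into consecutive intervals $E_j$ of length $h$. Let $\Lambda_j=\{\lambda\in\Lambda:\beta_\lambda\in E_j\}$, let $\ell_j$ be its length, and let $\Delta_j$ be the contribution of $\Lambda_j$ to $\widetilde\Delta(\theta)$.

By (A.1), an observation with $|R_i^0-\beta_\lambda|>2h$ lies in all or in none of the sets $H(\theta,\beta)$ and $H(0,\beta)$ with $\beta\in W_\lambda$. It therefore cancels from $\widetilde M(\theta,\lambda)-\widetilde M(0,\lambda)$. So $\Delta_j$ depends only on the points with $R_i^0\in E_{j-2}\cup\dots\cup E_{j+2}$, which gives $4$-dependence.

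Let $\varphi_j$ be the supremum of $f\circ F^{-1}$ over these five intervals. By Assumption 2, $f\circ F^{-1}(\beta)$ is of exact order $\beta^{\kappa_-/(1+\kappa_-)}$ near $0$, and similarly near $1$. Hence $\varphi_j\ell_j\le Ch$ and $\ell_j\le Ch^\eta$ for some $\eta>0$.

Let $\lambda\in\Lambda_j$ and $\beta\in W_\lambda$. By (A.1), the sets $H(\theta,\beta)$ and $H(0,\beta)$ differ within a slab of probability at most $C\|\theta\|\varphi_j$. They have equal probability, so the mean of $T(H(\theta,\beta),\lambda)-T(H(0,\beta),\lambda)$ does not depend on $\lambda$. Evaluating it at $\psi_0(F^{-1}(\beta))$ bounds its absolute value by
$$Cn\|\theta\|^2\varphi_j\le CL^{3/2}\sqrt{n\|\theta\|\varphi_j}.$$
Lemma 1 now gives, w.o.p. and for all such $j$, $\lambda$ and $\beta$,
$$\big|T(H(\theta,\beta),\lambda)-T(H(0,\beta),\lambda)\big|\le CL^2\big(\sqrt{n\|\theta\|\varphi_j}+1\big).\tag{A.7}$$
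Take $B_j=CL^2\ell_j\big(\sqrt{n\|\theta\|\varphi_j}+1\big)$ and use $\sum_j\ell_j\le1$. ∎

### A.3 The Lower Bound

Throughout this section, $\theta$ is a fixed vector with $\|\theta\|=\delta:=n^{-4/9}L^{-3}$.

**Proof of Theorem 1(ii).** Lemma L.1 shows that $\sigma^2=\operatorname{Var}\widetilde\Delta(\theta)\ge cn^{2/9}L^{-11}$.

We use Theorem 2.6 of Chen and Shao (2004). For a sum of centered $m$-dependent variables $\zeta_j$ with total variance one, it bounds the Kolmogorov distance from the standard normal law by $75(10m+1)^2\sum_j\mathbb E|\zeta_j|^3$. By Lemma U.3,
$$\sum_j\mathbb E|\Delta_j-\mathbb E\Delta_j|^3\le C\max_jB_j\sum_jB_j^2+o(1)=O(n^{1/3-c})=o(\sigma^3).$$
Thus $\{\widetilde\Delta(\theta)-\mathbb E\widetilde\Delta(\theta)\}/\sigma$ is asymptotically standard normal.

Put $b_n=n^{1/9}L^{-6}=n\delta^2$. Then $b_n=o(\sigma)$, and $|\mathbb E\widetilde\Delta(\theta)|\le Cb_n$ by Lemma U.2. Hence $\mathbb P\{\widetilde\Delta(\theta)>2b_n\}\to1/2$. By (A.5) and Lemma L.3, the sample of size $n$ satisfies
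$$\liminf_{n\to\infty}\mathbb P\{\Delta(\theta)>b_n\}\ge\tfrac12 .$$

On the other hand, the uniform version of (A.6) shows that w.o.p.
$$\sup\big\{\Delta(\tilde\theta):\|\tilde\theta\|\le n^{-4/9}L^{-21}\big\}\le Cn^{1/9}L^{-13/2}<b_n .$$
When both events occur, no maximizer of $\Delta$ lies within distance $n^{-4/9}L^{-22}$ of $\alpha_0$. ∎

#### A.3.1 Supplementary Results for the Lower Bound

**Lemma L.1.** $\operatorname{Var}\widetilde\Delta(\theta)\ge cn^{2/3}\delta L^{-8}$.

**Proof.** Let $\mathcal U$ be the $\sigma$-field generated by the points $(U_i,Y_i)$, numbered by increasing $U_i$. Given $\mathcal U$, the $V_i$ are independent, and $V_i$ has the law of $V$ given $U=U_i$.

Put $m=\psi_0\circ F^{-1}$, which is Lipschitz on $F([-r,r])$. Put $\tau=C_0L^2\sqrt{n\delta}$ with $C_0$ large. Since $Y$ is bounded and its conditional variance is bounded below, there is $c_1>0$ with $\mathbb P\{Y\ge\psi_0(U)+c_1\mid X\}\ge c_1$.

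Let $\mathcal G$ be the event on which Lemma 1, (A.5) and (A.7) hold, and on which, for every $|t|\le3r/4$, at least $cn\delta$ observations satisfy
$$|U_i-t|\le r\delta/4,\qquad\theta'V_i\le-r\delta/2,\qquad Y_i\ge\psi_0(U_i)+c_1.\tag{A.8}$$
To check the last property, divide $[-r,r]$ into intervals of length about $r\delta/8$. In each of them, the number of observations meeting the last two conditions is Poisson with mean at least $cn\delta$. By Chernoff's bound, $\mathcal G$ holds w.o.p.

*Step 1: there are few near-maximizers.* Call $\beta$ a *near-maximizer* if, for some $\lambda\in\Lambda_0$,
$$|\beta-\beta_\lambda|\le h/2\qquad\text{and}\qquad T(H(0,\beta),\lambda)\ge\widetilde M(0,\lambda)-2\tau .$$
This notion depends only on $\mathcal U$. On $\mathcal G$, (A.5) and (A.7) show that $\widehat\beta(\theta,\lambda)$ is a near-maximizer for every $\lambda\in\Lambda_0$.

Cover $[0,1]$ by consecutive cells of length $\delta$. Call a cell *critical* if it contains a near-maximizer. Suppose that $\mathcal G$ holds and that $[z,z+\delta]$ is critical, with associated level $\lambda$. Then $|\lambda-m(z)|\le Ch$ and $[z-h/4,z+h/4]\subset W_\lambda$. By Lemma 1, the sum of $Y_i-\lambda$ over any subinterval of the cell is at most $\tau$ in absolute value.

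Moving the threshold away from the near-maximizer gains at most $2\tau$. Therefore, for all $t\le h/5$,
$$\sum_{z+\delta<R_i^0\le z+\delta+t}\{m(z)-Ch-Y_i\}\le3\tau,\qquad\sum_{z-t<R_i^0\le z}\{Y_i-m(z)-Ch\}\le3\tau .$$
These two events do not involve $\lambda$, and they are independent. By Lemma L.2, each has probability at most $C\tau h$. The expected number of critical cells on $\mathcal G$ is thus at most $C\tau^2h^2/\delta\le Cn^{1/3}L^8$.

Let $\mathcal I$ be the $\mathcal U$-measurable set of those $i$ for which $Y_i\ge\psi_0(U_i)+c_1$ and $R_i^0$ is within $C_1\delta$ of a critical cell, where $C_1$ is a large constant. On $\mathcal G$, each cell holds at most $Cn\delta$ points. By Markov's inequality, with probability at least $1/2$,
$$|\mathcal I|\le Cn^{4/3}\delta L^8\qquad\text{and}\qquad\mathbb P\{\mathcal G\mid\mathcal U\}\ge\tfrac12.\tag{A.9}$$

*Step 2: the observations in $\mathcal I$ have a large total influence.* Let $\sigma_i^2$ be the variance, given $\mathcal U$, of $\mathbb E[\widetilde\Delta(\theta)\mid\mathcal U,V_i]$. For $i\in\mathcal I$, replace $V_i$ by a conditionally independent copy $V_i^*$. Denote the resulting rank by $R_i^*$ and the resulting criterion by $\widetilde\Delta^{(i)}$.

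The replacement affects only levels with $|\beta_\lambda-R_i^0|\le2h$, and for these $Y_i-\lambda\ge c_1/2$. So if $R_i^*>R_i^\theta$, no $\widetilde M(\theta,\lambda)$ decreases. If in addition $R_i^\theta\le\widehat\beta(\theta,\lambda)<R_i^*$, then $\widetilde M(\theta,\lambda)$ increases by at least $c_1/2$, as one sees by keeping the old maximizer. Consequently,
$$\sqrt2\,\sigma_i\ge\mathbb E\Big[\big\{\widetilde\Delta^{(i)}-\widetilde\Delta(\theta)\big\}\mathbb 1_{\{R_i^*>R_i^\theta\}}\,\Big|\,\mathcal U\Big]\ge c\int_{\Lambda_0}\mathbb P\big\{R_i^\theta\le\widehat\beta(\theta,\lambda)<R_i^*\,\big|\,\mathcal U\big\}\,d\lambda.\tag{A.10}$$
The first inequality follows by conditioning on $(V_i,V_i^*)$ and applying Cauchy–Schwarz.

Fix $\lambda\in\Lambda_0$ and work on $\mathcal G$. Abbreviate $\widehat\beta=\widehat\beta(\theta,\lambda)$ and write $H(\theta,\widehat\beta)=\{U+\theta'V>t\}$. Then $|t-F^{-1}(\widehat\beta)|\le K\delta$ and $|t|\le3r/4$.

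Each of the at least $cn\delta$ observations in (A.8) belongs to $\mathcal I$ and has $R_i^\theta\le\widehat\beta$. For each of them, given the data, $\theta'V_i^*\ge r\delta/2$ has probability at least $c$, and this implies $R_i^*>\widehat\beta$. Summing (A.10) over $\mathcal I$ therefore gives $\sum_{i\in\mathcal I}\sigma_i\ge cn\delta$ on the event (A.9).

*Step 3: conclusion.* Given $\mathcal U$, the centered projections of $\widetilde\Delta(\theta)$ on the individual $V_i$ are orthogonal. So on the event (A.9),
$$\operatorname{Var}\{\widetilde\Delta(\theta)\mid\mathcal U\}\ge\sum_{i\in\mathcal I}\sigma_i^2\ge\frac{c(n\delta)^2}{|\mathcal I|}\ge cn^{2/3}\delta L^{-8}.$$
Taking expectations proves the lemma. ∎

**Lemma L.2.** *Let $Z$ start at zero and jump at the times of a Poisson process of rate $n$. Given these times, suppose the jumps $\xi$ are independent, with laws that depend only on their own time and satisfy $|\xi|\le2$, $\mathbb E\xi\ge-C_2h$ and $\mathbb E\xi^2\ge c_2$. Then*
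$$\mathbb P\Big\{\sup_{t\le h/5}Z(t)\le3\tau\Big\}\le C\tau h .$$

**Proof.** Put $B=c_2/(4C_2h)$, $G=3\tau+3-Z$ and $g(x)=x-x^2/(2B)$. Since $\tau h\to0$, the process $G$ starts in $[3,B-2]$ for large $n$. Let $\varsigma$ be the minimum of $h/5$ and the exit time of $G$ from this interval.

Before time $\varsigma$, the drift of $g(G)$ equals
$$n\big\{-g'(G)\,\mathbb E\xi-\mathbb E\xi^2/(2B)\big\}\le-c_2n/(4B),$$
because $0\le g'(G)\le1$. Optional stopping gives
$$\mathbb E\,g(G(\varsigma))+\frac{c_2n}{4B}\,\mathbb E\varsigma\le3\tau+3,$$
and $g(G(\varsigma))\ge0$ because $G(\varsigma)\in[1,B]$.

On the event in the lemma, either $\varsigma=h/5$, or $G(\varsigma)>B-2$ and hence $g(G(\varsigma))\ge B/3$. Its probability is thus at most $C\tau\{B/(nh)+1/B\}$. This is at most $C\tau h$, since $nh^3\ge1$. ∎

**Lemma L.3.** *Compute $\Delta(\theta)$ from the first $N$ and from the first $n$ terms of one i.i.d. sequence that is independent of $N$. With probability tending to one, the two values differ by at most $Cn^{1/12}L^3$.*

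**Proof.** With probability tending to one, $k=|N-n|\le\sqrt nL$. Let $T^+$ be the analogue of $T$ for the $k$ additional observations.

Fix $\tilde\theta\in\{0,\theta\}$ and $\lambda\in\Lambda$. Let $H_1$ and $H_2$ be maximizing half-spaces for the smaller and the larger sample. Passing from the smaller to the larger sample changes $M(\tilde\theta,\lambda)$ by an amount between $T^+(H_1,\lambda)$ and $T^+(H_2,\lambda)$.

Apply Proposition 2(c) to both samples and Lemma 1 to the additional observations. For $j=1,2$, uniformly in $\lambda$,
$$|T^+(H_j,\lambda)-T^+(H_\lambda,\lambda)|\le Ckn^{-2/3}L^2+C\big(L\sqrt{kh}+L^2\big)\le Cn^{1/12}L^3 .$$
The term $T^+(H_\lambda,\lambda)$ is the same for $\tilde\theta=0$ and $\tilde\theta=\theta$, so it cancels from $\Delta(\theta)$. Proposition 2(a) handles the levels outside $\Lambda$. ∎

## B Verification of Assumptions 1–3 for Example 1

**Assumption 1.** Part (i) is immediate. Every line meets the convex support in a segment, and $p$ is bounded and Lipschitz on that segment. Integrating over the lines parallel to $\alpha_0$ gives part (ii).

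**Assumption 2.** The density $f(u)$ is comparable to the volume of the section of the support by $\{\alpha_0'x=u\}$, which is positive on $(u_-,u_+)$. For a ball, the assumption holds with $\kappa_\pm=(d-1)/2$. For a polytope, the section volume is a nonzero polynomial near each endpoint, and $\kappa_\pm$ are its orders of vanishing.

**Assumption 3.** In case (a), $Q_u$ is the Bernoulli law with mean $\psi_0(u)$. In case (b), it is a fixed $C^2$ density shifted by $\psi_0(u)$. Taylor's theorem gives part (i) in both cases. Part (ii) follows from the compactness of $[u_-,u_+]$.
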